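# Parallel repetition for general games has exponent two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every two-player game with value $1-\varepsilon$ and answer length $s$ satisfies $\mathrm{val}(G^n)\le\exp(-\Omega(\varepsilon^2n/s))$. This improves Holenstein's cubic bound, and the exponent $2$ is optimal by Raz's counterexample. We also prove a nearly quadratic concentration bound, strong parallel repetition for all free games, and nearly strong parallel repetition for all games on expanders. The main tool is a coordinate embedding that is fortified at many scales at once.

## 1. Introduction

A game $G$ consists of a distribution $\mu$ on $\mathcal X\times\mathcal Y$ and a loss function $L:\mathcal X\times\mathcal Y\times\mathcal A\times\mathcal B\to\{0,1\}$. All sets are finite. For $(x,y)\sim\mu$, Alice sees $x$ and answers $a$, and Bob sees $y$ and answers $b$. They win if $L(x,y,a,b)=0$. The players are classical and may share randomness. In $G^n$ they receive $n$ independent question pairs and must win all of them. Throughout,
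$$\mathrm{val}(G)=1-\varepsilon,\qquad s=\log(4|\mathcal A|).$$
By symmetry, $\mathcal A$ may be taken to be the smaller answer set.

### Previous results

Raz [Raz98] proved that $\mathrm{val}(G^n)$ decays exponentially. Holenstein [Hol09] obtained the bound $\exp(-\Omega(\varepsilon^3n/\log|\mathcal A||\mathcal B|))$. This has remained the best dependence on $\varepsilon$ for general games; see [Sur26]. Recent work on entangled games also reaches exponent three; see [Ent26].

Rao [Rao11] proved $\exp(-\Omega(\varepsilon^2n))$ for projection games. Raz [Raz11] showed that the odd cycle game, which has binary answers, satisfies $\mathrm{val}(G^n)\ge\exp(-O(\varepsilon^2n))$ for large $n$. He noted that the exact exponent for general games remained to be determined. Dinur and Steurer [DS14, §7] also list tight bounds for general games as open. Dependence on the answer length is necessary [FV02], and games of small value are treated in [BG15].

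Three related bounds for general predicates have the same extra power.

- For winning a fraction $\mathrm{val}(G)+t$ of the coordinates, Rao's concentration bound [Rao11] has rate cubic in $t$.
- For *free* games, where $\mu$ is a product, Barak, Rao, Raz, Rosen and Shaltiel [BRRRS09] obtained a rate quadratic in $\varepsilon$.
- For games on expanders, Raz and Rosen [RR12] obtained a rate quadratic in $\varepsilon$.

The last two papers obtain a linear rate, called *strong* parallel repetition, only for projection games.

### New results

There is an absolute constant $c>0$ such that the following hold for every game and every $n\ge1$.

**Theorem 1.** $\mathrm{val}(G^n)\le\exp(-c\,\varepsilon^2n/s)$.

With the odd cycle game, this shows that the exponent for general games is exactly $2$.

**Theorem 2.** For $0<t\le\varepsilon$, every strategy wins at least $(1-\varepsilon+t)n$ coordinates with probability at most
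$$\exp\left(-\frac{c\,t^2n}{s\log^2(2/t)}\right).$$

The *spectral gap* of $\mu$ is one minus the largest correlation between a function of $x$ and a function of $y$. For a biregular graph, this is one minus the second normalized singular value.

**Theorem 3.** If $\mu$ has spectral gap $\zeta>0$, then
$$\mathrm{val}(G^n)\le\exp\left(-\frac{c\,\zeta\varepsilon n}{s\log^3(2/(\zeta\varepsilon))}\right).$$

**Theorem 4.** If $G$ is free, then $\mathrm{val}(G^n)\le\exp(-c\,\varepsilon n/s)$.

Independent play shows that the powers of $t$ and $\varepsilon$ in Theorems 2–4 are optimal. We do not know whether the logarithms in Theorems 2 and 3 are needed, or whether Theorem 1 is tight in $\varepsilon$ and $s$ simultaneously.

### The idea

Our proof has a parallel in the interplay between embeddings and fortification found by Moshkovitz, Ramnarayan and Yuen [MRY16]. They observe that proofs of parallel repetition give *robust embeddings*: one copy of $G$ can be played inside the repeated game even after conditioning. If the blowup is small, freezing a short index turns such an embedding into a good strategy on a large rectangle. They derive a barrier from this, because a *fortified* game [Mos14] gains almost nothing from restriction to a large rectangle.

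Here a similar interplay appears in the positive direction. We attach to Alice's repeated input a label that carries little information, so that the embedding survives freezing the label. We choose the label so that it fortifies the conditioned strategy. Once the label is fixed, restricting Alice's input further, even to one typical point, barely changes the loss of any of her answers against Bob.

Suppose $\mathrm{val}(G^n)=e^{-\delta n}$ and put $\eta=\sqrt{\delta s}$. At scale $j$, the players disagree on the label with probability about $2^j\eta$. If they agree, they lose with probability about $4^{-j}$. One scale gives $\varepsilon=O(2^j\eta+4^{-j})$, which optimizes to Holenstein's bound.

We use all scales together. A first disagreement at scale $j+1$ costs only about $4^{-j}$, because the strategy is already fortified at scale $j$. The total loss is about $\sum_j2^j\eta\cdot4^{-j}=O(\eta)$.

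Dependency breaking and correlated sampling come from [Raz98, Hol09]. Our labels describe exponential reweightings, in the spirit of boosting proofs of the dense model theorem [TTV09]. We select them by the exponential mechanism [MT07]. Theorem 4 has a separate proof, which uses an Occam union bound [BEHW87] and decoy pairs similar to those of [SZ20]. The proofs assume only standard information theory.

## 2. Preliminaries

Logarithms are natural, and $\lesssim$ hides absolute constants. We delete questions of marginal probability zero. For a distribution $\nu$ on $\mathcal B$, write $L(x,y,a,\nu)=\mathbb E_{b\sim\nu}L(x,y,a,b)$. We write $Q(Z\mid H)$ for the conditional law of $Z$ given $H$ under $Q$.

Let $D$ denote relative entropy. We use the chain rule, convexity, and *superadditivity*: if $q$ is a product distribution, then $\sum_kD(p_k\|q_k)\le D(p\|q)$.

The Hellinger distance $h(p,q)=\|\sqrt p-\sqrt q\|_2$ is a metric and does not increase on taking marginals. Its square is convex, and $\mathrm{TV}\le h\le\sqrt D$. For $0\le\phi\le1$,
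$$\mathbb E_p\phi\le\mathbb E_q\phi+h(p,q),\qquad \mathbb E_p\phi\le2\,\mathbb E_q\phi+2h^2(p,q).\tag{1}$$
The second inequality follows from $p\le2q+2(\sqrt p-\sqrt q)^2$.

## 3. An embedding fortified at every scale

Fix a deterministic strategy for $G^n$, with answers $A_k(X^n)$ and $B_k(Y^n)$. Let $P=\mu^n$. Let $W$ be an event with $P(W)\ge e^{-\delta n}$, where $\delta>0$. Put $Q=P(\cdot\mid W)$, so that $D(Q\|P)\le\delta n$. Define
$$\ell=\frac1n\sum_k\mathbb E_QL(X_k,Y_k,A_k,B_k),\qquad \eta=\sqrt{\delta s}.$$
Assume $\eta\le1/2$, and set
$$J=\lceil\log_2(1/\eta)\rceil,\qquad\gamma_j=4^js,\qquad\lambda_j=\gamma_j\delta=4^j\eta^2.$$
Thus $\delta\le\lambda_0$ and $\lambda_{J-1}<1\le\lambda_J$. Fix any $\kappa_1,\dots,\kappa_J\in(0,1/2]$.

**Proposition 5.** There exist

- a finite set $\mathcal Z$ and maps $R_1,\dots,R_J$ on it, each determining the previous ones;
- distributions $p_x,q_y$ on $\mathcal Z$;
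- answers $a(z)\in\mathcal A$ and distributions $\nu(y,z)$ on $\mathcal B$;
- functions $\Delta_j(x,y,z)\ge0$,

with the following properties. Write
$$\mathbf p(x,y,z)=\mu(x,y)p_x(z),\qquad\mathbf q(x,y,z)=\mu(x,y)q_y(z).$$
Suppressing $x,y$ from the notation, put
$$\Lambda(z,z')=L(x,y,a(z),\nu(y,z')),\qquad \xi_j(z)=\min\{1,\lambda_je^{\gamma_j\kappa_j\Delta_j(z)-s}\}^{1/2}.$$
Then, for $1\le j\le J$:

**(E1)** $\mathbb E_{\mathbf p}\Lambda(z,z)\le\min\{\ell+2\eta,\ 2\ell+6\eta^2\}$.

**(E2)** $\mathbb E_\mu h^2(p_x(R_j),q_y(R_j))\lesssim\lambda_j$.

**(E3)** If $R_j(z)=R_j(z')$, then $\Lambda(z,z')\le(1+4\kappa_j)\Lambda(z,z)+3\Delta_j(z)+3\Delta_j(z')$.

**(E4)** $\mathbb E_{\mathbf p}\xi_j^2\lesssim\lambda_j$ and $\mathbb E_{\mathbf q}\xi_j^2\lesssim\lambda_j$.

Property (E2) is robustness of the embedding. Properties (E3) and (E4) are fortification. The rest of this section proves the proposition.

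### 3.1 Views

Extend both $P$ and $Q$ by *decoys*: given $(X^n,Y^n)$, draw $X'_k\sim\mu(\cdot\mid Y_k)$ independently for each $k$. This does not change $D(Q\|P)$.

For $\sigma\in\{0,1,2\}^n$, let $\Omega_\sigma$ be the list whose $k$th entry is
$$X_k\ \text{ if }\sigma_k=0,\qquad Y_k\ \text{ if }\sigma_k=1,\qquad(X_k,Y_k,X'_k)\ \text{ if }\sigma_k=2.$$
Let $H_\sigma=(\Omega_\sigma,X^n)$. Independence of the coordinates gives $P(Y^n\mid H_\sigma)=P(Y^n\mid\Omega_\sigma)$.

We choose $(i,\sigma)$ at random, independently of the questions, as follows. Draw $\theta$ uniformly from $[0,1]$. Given $\theta$, let the $\sigma_k$ be independent, taking the values $0,1,2$ with probabilities $(1-\theta)/2,\ 1/2,\ \theta/2$. Draw $i$ uniformly from $[n]$. Let $\sigma^e$ be $\sigma$ with its $i$th entry replaced by $e$.

For any real functions $F,F_1,\dots,F_n$ on $\{0,1,2\}^n$,
$$\mathbb E[F(\sigma^0)-F(\sigma^2)]\le\frac2n(\max F-\min F),\tag{2}$$
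$$\mathbb E\,F_i(\sigma^1)=\frac2n\,\mathbb E\sum_{k:\sigma_k=1}F_k(\sigma).\tag{3}$$
For (2), integrate the identity $\frac d{d\theta}\mathbb E[F(\sigma)\mid\theta]=\frac n2\mathbb E[F(\sigma^2)-F(\sigma^0)\mid\theta]$. For (3), note that the event $\sigma_k=1$ has probability $1/2$ and is independent of the other entries.

### 3.2 Labels

Fix a scale $j$, and write $\gamma,\lambda,\kappa$ for its parameters. Also fix $\sigma$.

A *test* at a coordinate $k$ with $\sigma_k=2$ is a choice of a sign, an answer $a\in\mathcal A$, and one of the words "real" and "decoy". There are $4|\mathcal A|=e^s$ tests at $k$. Given $\Omega_\sigma$, a test defines the function
$$y^n\longmapsto\pm\kappa\,L(x,Y_k,a,B_k(y^n)),$$
where $x=X_k$ for "real" and $x=X'_k$ for "decoy".

A *label* $u$ selects at most one test at each coordinate with $\sigma_k=2$. Let $|u|$ be the number of selected tests, and let $T_u$ be the sum of their functions. Give $u$ the weight $\rho(u)=(\lambda e^{-s})^{|u|}$. The total weight is at most $(1+\lambda)^n\le e^{\lambda n}$.

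A label describes a model of Bob's input,
$$P_u(y^n\mid\Omega_\sigma)\ \propto\ P(y^n\mid\Omega_\sigma)\,e^{T_u(y^n)}.$$
The error of this model is
$$d_\sigma(u)=D\big(Q(Y^n\mid H_\sigma)\,\big\|\,P_u(\cdot\mid\Omega_\sigma)\big),$$
a finite nonnegative function of $H_\sigma$. We select a label from the distribution
$$M_\sigma(u\mid H_\sigma)=\frac{\rho(u)e^{-\gamma d_\sigma(u)}}{\Gamma_\sigma},\qquad\Gamma_\sigma=\sum_u\rho(u)e^{-\gamma d_\sigma(u)}.$$

Put
$$\Psi(\sigma)=\mathbb E_Q\,d_\sigma(\varnothing),\qquad\Phi(\sigma)=-\mathbb E_Q\log\Gamma_\sigma.$$
The chain rule gives $0\le\Psi\le\delta n$. Since $e^{-\gamma d_\sigma(\varnothing)}\le\Gamma_\sigma\le e^{\lambda n}$, we have $|\Phi|\le\lambda n$. By (2),
$$\mathbb E[\Phi(\sigma^0)-\Phi(\sigma^2)]\le4\lambda.\tag{4}$$
If $\bar\rho$ is $\rho$ normalized to a probability distribution, then
$$\mathbb E_QD(M_\sigma\|\bar\rho)\le\Phi(\sigma)+\lambda n\le2\lambda n.\tag{5}$$

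We now examine the two steps $\sigma^0\to\sigma^1\to\sigma^2$ for fixed $(i,\sigma)$.

**The first step controls stability of the label.** The label sets for $\sigma^0$ and $\sigma^1$ coincide. The view $H_{\sigma^1}$ is equivalent to $(H_{\sigma^0},Y_i)$. Both distributions in $d_{\sigma^1}(u)$ arise from those in $d_{\sigma^0}(u)$ by conditioning on $Y_i$. By the chain rule, $\mathbb E_Q[d_{\sigma^1}(u)\mid H_{\sigma^0}]\le d_{\sigma^0}(u)$ for every $u$. Since $M_{\sigma^0}$ depends only on $H_{\sigma^0}$,
$$\begin{aligned}\mathbb E_QD(M_{\sigma^0}\|M_{\sigma^1})&=\Phi(\sigma^0)-\Phi(\sigma^1)+\gamma\,\mathbb E_Q\mathbb E_{u\sim M_{\sigma^0}}[d_{\sigma^1}(u)-d_{\sigma^0}(u)]\\&\le\Phi(\sigma^0)-\Phi(\sigma^1).\end{aligned}\tag{6}$$

**The second step controls accuracy of the model.** The view $H_{\sigma^2}$ adds only $X'_i$ to $H_{\sigma^1}$. This does not change the conditional law of $Y^n$. Hence $d_{\sigma^2}(u)=d_{\sigma^1}(u)$ whenever $u$ has no test at $i$.

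For such a label $u$ and a test $\tau$ at $i$, define
$$g(u,\tau)=d_{\sigma^1}(u)-d_{\sigma^2}(u\cup\{\tau\}),\qquad w(u)=\lambda e^{-s}\sum_\tau e^{\gamma g(u,\tau)}.$$
Then $\Gamma_{\sigma^2}/\Gamma_{\sigma^1}=\mathbb E_{u\sim M_{\sigma^1}}[1+w(u)]$. Jensen's inequality gives
$$\mathbb E_Q\mathbb E_{u\sim M_{\sigma^1}}\log(1+w(u))\le\Phi(\sigma^1)-\Phi(\sigma^2).\tag{7}$$

The left sides of (6) and (7) are nonnegative. By (4), each has mean at most $4\lambda$ over $(i,\sigma)$.

### 3.3 The construction

For $e\in\{0,1\}$, define an experiment $Q^e$. Draw $(i,\sigma)$, and draw the questions and decoys from $Q$. Then, independently for each $j$, draw a label $U_j$ from the scale-$j$ distribution $M_{\sigma^e}(\cdot\mid H_{\sigma^e})$.

Let $\sigma_{-i}$ and $\Omega_{-i}$ be $\sigma$ and $\Omega_\sigma$ with entry $i$ removed. Set
$$R_j=(i,\sigma_{-i},\Omega_{-i},U_1,\dots,U_j),\qquad Z=(R_J,X^n).$$
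Let $\mathcal Z$ be the union of the supports of $Z$ in the two experiments. Define
$$p_x=Q^0(Z\mid X_i=x),\qquad q_y=Q^1(Z\mid Y_i=y).$$
Using the components of $z$, define
$$a(z)=A_i(X^n),\qquad\nu(y,z)=Q(B_i\mid X^n,\Omega_{-i},Y_i=y).$$
Conditional laws on null events are chosen arbitrarily.

Let $\beta_j(y,z)$ be the law of $B_i$ in the scale-$j$ model $P_{U_j}(\cdot\mid\Omega_{\sigma^1})$, where entry $i$ of $\Omega_{\sigma^1}$ is $y$. It depends on $z$ only through $R_j(z)$. Put
$$\Delta_j(x,y,z)=\max_a\Big(\big|L(x,y,a,\nu)-L(x,y,a,\beta_j)\big|-\kappa_jL(x,y,a,\beta_j)\Big)_+,$$
where $\nu=\nu(y,z)$ and $\beta_j=\beta_j(y,z)$. Both $\Delta_j$ and $\xi_j$ depend on $z$ only through $(R_j,X^n)$.

### 3.4 Comparing the distributions

We prove four estimates:
$$D\big(Q^0(X^n,Y^n,R_j)\,\|\,Q^1(X^n,Y^n,R_j)\big)\lesssim\lambda_j,\tag{8}$$
$$D\big(Q^0(X_i,Y_i,Z)\,\|\,\mathbf p\big)\le3\delta,\tag{9}$$
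$$D\big(Q^1(X'_i,Y_i,Z)\,\|\,\mathbf q\big)\le\delta,\tag{10}$$
$$D\big(Q^1(X_i,Y_i,R_j)\,\|\,\mathbf q(x,y,R_j)\big)\lesssim\lambda_j.\tag{11}$$

By (6) and conditional independence of the labels, the left side of (8) is at most $\sum_{l\le j}4\lambda_l\lesssim\lambda_j$.

By convexity and superadditivity, the laws of $X_i$ and $Y_i$ each have relative entropy at most $\delta$ from the corresponding marginal of $\mu$. After applying the chain rule to (9)–(11), it remains to bound the conditional term for the other question.

For (9), the labels are independent of $Y_i$ given $(i,\sigma_{-i},H_{\sigma^0})$. So the conditional term is
$$\mathbb E\,D\big(Q(Y_i\mid H_{\sigma^0})\,\|\,\mu(\cdot\mid X_i)\big)=\mathbb E[\Psi(\sigma^0)-\Psi(\sigma^1)].$$
Since $\Psi(\sigma^1)=\Psi(\sigma^2)$, this is at most $2\delta$ by (2).

For (10), the conditional term is zero, because $X'_i$ has law $\mu(\cdot\mid Y_i)$ given $(Y_i,Z)$.

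For (11), fix any $\sigma$, draw the labels from the distributions $M_\sigma$, and let $S=\{k:\sigma_k=1\}$. The law $P(X_S\mid\Omega_\sigma)$ is the product of the laws $\mu(\cdot\mid Y_k)$. Superadditivity gives
$$\begin{aligned}&\sum_{k\in S}\mathbb E\,D\big(\mathrm{law}(X_k\mid\Omega_\sigma,U_{\le j})\,\|\,\mu(\cdot\mid Y_k)\big)\\&\qquad\le\mathbb E\,D\big(Q(X_S\mid\Omega_\sigma)\,\|\,P(X_S\mid\Omega_\sigma)\big)+I(X_S;U_{\le j}\mid\Omega_\sigma)\\&\qquad\le\delta n+\sum_{l\le j}2\lambda_ln.\end{aligned}$$
In the last step, the mutual information is at most the mean relative entropy of the labels, given $H_\sigma$, from the product of their priors $\bar\rho$. That quantity is bounded by (5). Now (3) shows that the conditional term in (11) is $O(\lambda_j)$.

### 3.5 Proof of (E1)–(E4)

**(E1).** In $Q^0$, with $(x,y)=(X_i,Y_i)$, the mean of $\Lambda(Z,Z)$ is exactly $\ell$. Apply (9) and (1).

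**(E2).** By (9), (8), (11) and the triangle inequality, the $(x,y,R_j)$ marginals of $\mathbf p$ and $\mathbf q$ have squared Hellinger distance $O(\lambda_j)$. Both have question marginal $\mu$, so this is (E2).

**(E3).** If $R_j(z)=R_j(z')$, then $z$ and $z'$ have the same model $\beta_j$. Put $v=L(x,y,a(z),\beta_j)$. By the definition of $\Delta_j$,
$$(1-\kappa_j)v\le\Lambda(z,z)+\Delta_j(z),\qquad\Lambda(z,z')\le(1+\kappa_j)v+\Delta_j(z').$$
Now use $(1+\kappa_j)/(1-\kappa_j)\le1+4\kappa_j\le3$.

**(E4).** Work in $Q^1$ at scale $j$. Let $x$ stand for either $X_i$ or $X'_i$. For an answer $a$, put
$$v_0=L(x,Y_i,a,\nu(Y_i,Z)),\qquad v=L(x,Y_i,a,\beta_j(Y_i,Z)).$$
Since $L$ takes values in $\{0,1\}$, the two corresponding tests at $i$ have gains
$$g(U_j,\tau)=\pm\kappa v_0-\log\big(1+(e^{\pm\kappa}-1)v\big)\ \ge\ \pm\kappa(v_0-v)-\kappa^2v.$$
Here we used $\log(1+r)\le r$ and $e^{\pm\kappa}-1\le\pm\kappa+\kappa^2$.

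So if $\Delta_j(x,Y_i,Z)>0$, some test has gain at least $\kappa\Delta_j$. If $\Delta_j=0$, then $\xi_j^2\le\lambda_j$. In either case,
$$\xi_j^2\le\lambda_j+\min\{1,w(U_j)\}\le\lambda_j+2\log(1+w(U_j)).$$
By (7) and (4), $\mathbb E_{Q^1}\xi_j^2\le9\lambda_j$ for both choices of $x$.

For $x=X'_i$, transfer this bound to $\mathbf q$ using (10) and (1). For $x=X_i$, transfer it to $\mathbf p$ using (8), (9) and (1). This proves Proposition 5. ∎

## 4. Proofs of Theorems 1 and 2

We need a form of correlated sampling whose failures cannot concentrate on the samples where $\xi_j$ is large.

**Lemma 6.** Using shared randomness, Alice can sample $z\sim p_x$ and Bob can sample $z'\sim q_y$ so that the following holds. For all $x,y,j$ and all $\phi\ge0$,
$$\mathbb E\big[\mathbf 1\{R_j(z)\ne R_j(z')\}\,\phi(z)\big]\le3\Big(\sum_{l\le j}h_l\Big)\big(\mathbb E_{p_x}\phi^2\big)^{1/2},$$
where $h_l=h(p_x(R_l),q_y(R_l))$. The symmetric bound holds for $\phi(z')$.

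*Proof.* First consider two distributions $p,q$ on a finite set $\mathcal R$. The players share independent uniform points $(r,v)\in\mathcal R\times[0,1]$. Alice takes the first point with $v<p(r)$, and Bob takes the first with $v<q(r)$. Their outputs have laws $p$ and $q$.

Both output $r$ with probability at least $\min\{p(r),q(r)\}/(1+\mathrm{TV}(p,q))$. So Alice outputs $r$ and Bob does not with probability at most
$$(p(r)-q(r))_++p(r)\,\mathrm{TV}(p,q).$$
We have $(p-q)_+\le2\sqrt p\,|\sqrt p-\sqrt q|$. Thus, if $r$ is Alice's output and $\psi\ge0$, Cauchy–Schwarz gives
$$\mathbb E[\mathbf 1\{\text{disagreement}\}\,\psi(r)]\le3h(p,q)(\mathbb E_p\psi^2)^{1/2}.\tag{12}$$

Now let the players sample $R_1,\dots,R_J$ in order by this procedure. Each uses their own conditional distribution, and each level uses fresh shared randomness. They then complete their samples privately.

Fix a level $l$. For a value $r$ of $R_{l-1}$, let $m(r)\le\min\{p_x(r),q_y(r)\}$ be the probability that both players obtain $r$. When $l=1$, there is a single trivial value $r$. Let $h(r)$ be the Hellinger distance between their conditional laws of $R_l$ given $r$.

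Apply (12) to $\psi=\mathbb E_{p_x}[\phi\mid R_l]$. A first disagreement at level $l$ contributes at most
$$3\sum_rm(r)h(r)\,\mathbb E_{p_x}[\phi^2\mid r]^{1/2}\le3\Big(\sum_r\sqrt{p_x(r)q_y(r)}\,h(r)^2\Big)^{1/2}(\mathbb E_{p_x}\phi^2)^{1/2}.$$
The identity $h^2(p,q)=2-2\sum\sqrt{pq}$ shows that the inner sum is $h_l^2-h_{l-1}^2\le h_l^2$, with $h_0=0$. Sum over $l\le j$. ∎

### The strategy for one copy of the game

The players sample $z,z'$ by Lemma 6. Alice answers $a(z)$, and Bob draws his answer from $\nu(y,z')$. Therefore $\varepsilon\le\mathbb E\Lambda(z,z')$.

For $1\le j\le J$, define the failure event
$$F_j=\{R_j(z)\ne R_j(z')\}\cup\{\xi_j(z)=1\}\cup\{\xi_j(z')=1\}.$$
Let $F_{J+1}$ be the sure event. We claim that
$$\Pr(F_{j+1})\lesssim\sqrt{\lambda_j}\quad(0\le j\le J),\tag{13}$$
$$\mathbb E\big[\mathbf 1_{F_{j+1}}(\xi_j(z)+\xi_j(z'))\big]\lesssim\lambda_j\quad(1\le j\le J).\tag{14}$$
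For $j=J$, both follow from $\lambda_J\ge1$.

Let $j<J$. For the disagreement part of $F_{j+1}$, apply Lemma 6 with $\phi=1$ or $\phi=\xi_j$. Then average over $(x,y)$ using Cauchy–Schwarz, (E2) and (E4). The other two parts of $F_{j+1}$ have probability $O(\lambda_j)$ by (E4). This suffices for (13), and Cauchy–Schwarz bounds their contribution to (14) by $O(\lambda_j)$.

When $\xi_j<1$, its definition gives $\gamma_j\kappa_j\Delta_j=s+\log(\xi_j^2/\lambda_j)$. We have $s\ge1$, $2\log r\le r$ for $r>0$, and $\log(1/\lambda_j)\le2J$. Hence
$$\xi_j<1\quad\Longrightarrow\quad\Delta_j\le\frac{4^{-j}}{\kappa_j}\Big(1+\min\Big\{\frac{\xi_j}{\sqrt{\lambda_j}},\,2J\Big\}\Big).\tag{15}$$

Let $N\in\{0,\dots,J\}$ be the least index for which $F_{N+1}$ occurs. If $N=0$, bound the loss by $1$. This case has probability $O(\eta)$.

If $N=j\ge1$, then $F_j$ does not occur, so (E3) and (15) apply at scale $j$. Also $F_{j+1}$ occurs, so (13) and (14) give
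$$\mathbb E\big[\mathbf 1_{N=j}(\Delta_j(z)+\Delta_j(z'))\big]\lesssim\frac{4^{-j}\sqrt{\lambda_j}}{\kappa_j}=\frac{2^{-j}\eta}{\kappa_j}.$$
Summing over $j$ and using (E1), we obtain
$$\varepsilon\le\ell+O(\eta)+4\sum_{j=1}^J\kappa_j\,\mathbb E[\mathbf 1_{N=j}\Lambda(z,z)]+O\Big(\eta\sum_{j=1}^J\frac{2^{-j}}{\kappa_j}\Big).\tag{16}$$

**Proof of Theorem 1.** Let $W$ be the event that an optimal deterministic strategy wins every coordinate. We may assume $P(W)>0$. Take any $\delta>0$ with $P(W)\ge e^{-\delta n}$. Here $\ell=0$.

If $\eta\le1/2$, choose $\kappa_j=1/2$ for all $j$. The third term in (16) is at most $2\,\mathbb E\Lambda(z,z)\le4\eta$, and the last sum is at most $2$. So $\varepsilon\lesssim\eta$. This also holds trivially if $\eta>1/2$. Thus $\delta\gtrsim\varepsilon^2/s$. ∎

**Proof of Theorem 2.** It suffices to treat deterministic strategies. Let $W$ be the event of winning at least $(1-\varepsilon+t)n$ coordinates, and take $\delta$ as before. Now $\ell\le\varepsilon-t$.

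If $\eta\le1/2$, choose $\kappa_j=2^{-j}$. By (13), each scale contributes $O(\eta)$ to (16). Hence $t\lesssim\eta\log(2/\eta)$. In particular $t\lesssim\sqrt\eta$, so $\log(2/\eta)\lesssim\log(2/t)$. It follows that $\eta\gtrsim t/\log(2/t)$. This also holds if $\eta>1/2$. Squaring gives the required bound on $\delta$. ∎

## 5. Proof of Theorem 3

Let $W$ be the event of winning every coordinate, and take $\delta$ as before. We must show that $\eta^2\gtrsim\zeta\varepsilon/\log^3(2/(\zeta\varepsilon))$, so we may assume $\eta\le1/2$. Apply Proposition 5 with $\kappa_j=1/2$. We change only the sampling procedure.

For vector-valued $f(x)$ and $g(y)$, the spectral gap gives
$$\mathbb E_\mu\|f-g\|^2\ge\|\mathbb Ef-\mathbb Eg\|^2+\zeta(\mathrm{Var}f+\mathrm{Var}\,g)\ge\zeta\,\mathbb E_{\mu_X\times\mu_Y}\|f-g\|^2.$$
Apply this to the square roots of $p_x(R_j)$ and $q_y(R_j)$, and put $\pi=\mathbb E_yq_y$. By (E2) and convexity,
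$$\mathbb E_xh^2(p_x(R_j),\pi(R_j))\lesssim\lambda_j/\zeta.$$
The triangle inequality gives the same bound for $q_y$.

The players publicly draw $z^*\sim\pi$ and set $r_l=R_l(z^*)$. Alice finds the largest $m\in\{0,\dots,J\}$ such that $p_x(r_l)\ge\pi(r_l)/2$ for all $1\le l\le m$. She samples $z$ from $p_x$ conditioned on $R_m=r_m$, with no conditioning if $m=0$. Bob does the same with $q_y$ to obtain $z'$.

Each value of $m$ contributes at most $2p_x$ to the law of Alice's sample. So that law is pointwise at most $2(J+1)p_x$, and similarly for Bob.

For any distribution $p$, we have $\pi\{r:p(r)<\pi(r)/2\}\le12h^2(p,\pi)$. Hence a player has $m<j$ with probability $O(\lambda_j/\zeta)$. Define $F_j$ and $N$ as in Section 4. Together with (E4), these facts give
$$\Pr(F_{j+1})\lesssim J\lambda_j/\zeta\qquad(0\le j\le J).$$
By the second bound in (E1), $\mathbb E\Lambda(z,z)\lesssim J\eta^2$.

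On $\{N=j\}$ with $j\ge1$, (E3) and (15) give $\Lambda(z,z')\le3\Lambda(z,z)+O(J4^{-j})$. Therefore
$$\varepsilon\lesssim J\eta^2+\sum_{j=0}^J\frac{J\lambda_j}{\zeta}\cdot J4^{-j}\lesssim\frac{\eta^2\log^3(2/\eta)}{\zeta}.$$
In particular $\zeta\varepsilon\lesssim\eta$, so $\log(2/\eta)\lesssim\log(2/(\zeta\varepsilon))$. The required bound follows. ∎

## 6. Proof of Theorem 4

Let $\mu=\mu_X\times\mu_Y$. Fix a deterministic strategy that wins every coordinate with probability $e^{-K}>0$. Let $Q$ be $P$ conditioned on this event. We show that $\varepsilon\lesssim sK/n$.

Draw independently $X\sim Q(X^n)$, decoys $X'\sim\mu_X^n$, and a uniform $S\in\{0,1\}^n$. Let $\Pi_i$ be the ordered pair with $X_i$ in position $S_i$ and $X'_i$ in the other position. Given these variables, draw independent samples $Y^{(1)},Y^{(2)},\dots$ from $Q(Y^n\mid X)$.

Let $C$ be a large absolute integer, fixed in Step 3. Let $U_k$ be the first $2k$ samples and $V_k$ the next $Ck$ samples. All sums over $k$ below range over $1,2,4,8,\dots$.

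### Step 1: An upper bound on shared information

Put $I_m=I(S;Y^{(1)},\dots,Y^{(m)}\mid\Pi)$. Since $P$ is a product across the players, $I_1\le I_Q(X^n;Y^n)\le K$. The increments
$$c_m=I_m-I_{m-1}=H(Y^{(m)}\mid\Pi,Y^{(1)},\dots,Y^{(m-1)})-H(Y^{(1)}\mid\Pi,S)$$
are nonnegative, and they are nonincreasing by exchangeability. With $w_t=c_t-c_{t+1}\ge0$ and $c_\infty=\lim c_m$, we have
$$I_m=mc_\infty+\sum_{t\ge1}w_t\min\{m,t\},\qquad\sum_tw_t\le K.$$

The samples are independent given $(\Pi,S)$, so
$$I(U_k;V_k\mid\Pi)=I_{2k}+I_{Ck}-I_{(C+2)k}.$$
In this expression $c_\infty$ cancels. The coefficient of $w_t$ is zero if $(C+2)k\le t$, and at most $t$ otherwise. Thus
$$\sum_k\frac{I(U_k;V_k\mid\Pi)}k\le2(C+2)K.\tag{17}$$

### Step 2: A lower bound from refuted decoys

A block of samples *refutes* position $e$ of $\Pi_i$ if there is no $a\in\mathcal A$ such that
$$L\big(\Pi_i(e),Y_i^{(l)},a,B_i(Y^{(l)})\big)=0\quad\text{for every sample }Y^{(l)}\text{ in the block}.$$
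The real position $S_i$ is never refuted, because $A_i(X)$ wins against every sample.

Let $r_i(m)$ be the probability, given $(\Pi,S)$, that a block of $m$ samples does not refute the decoy position of $\Pi_i$. This function is nonincreasing, and
$$r_i(m+m')\le r_i(m)r_i(m').\tag{18}$$

Fix $k$. Let $T$ be the set of $i$ for which both halves of $U_k$ refute a position of $\Pi_i$. That position is unique; call it $e_i$. Both $T$ and the $e_i$ are determined by $(\Pi,U_k)$. Define
$$f=\sum_{i\in T}\Big(\log\tfrac32-(\log3)\,\mathbf 1\{V_k\text{ does not refute position }e_i\text{ of }\Pi_i\}\Big).$$

Given $\Pi$, draw a copy $(\tilde S,\tilde V_k)$ of $(S,V_k)$ independently of $U_k$. Let $\tilde f$ be $f$ evaluated with $\tilde V_k$ in place of $V_k$. Since $\tilde V_k$ never refutes position $\tilde S_i$,
$$e^{\tilde f}\le\prod_{i\in T}\big(\tfrac12+\mathbf 1\{\tilde S_i\ne e_i\}\big).$$
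For fixed $(\Pi,U_k)$, this product would have mean $1$ if $\tilde S$ were uniform.

Let $P_0=(\mu_X\times\mu_X)^n$, and let $P_1$ be the actual law of $\Pi$. Since $Q(X^n)\le e^K\mu_X^n$ pointwise, each value of $\tilde S$ has conditional probability at most $2^{-n}e^KP_0(\Pi)/P_1(\Pi)$. Hence
$$\mathbb E\log\mathbb E[e^{\tilde f}\mid\Pi,U_k]\le K-D(P_1\|P_0)\le K.$$
The variational inequality $D(p\|q)\ge\mathbb E_pf-\log\mathbb E_qe^f$ now gives
$$I(U_k;V_k\mid\Pi)+K\ge\mathbb Ef=\sum_i\mathbb E\Big[(1-r_i(k))^2\big(\log\tfrac32-r_i(Ck)\log3\big)\Big].\tag{19}$$

### Step 3: Summing over scales

Let $m_i=\min\{m\ge1:r_i(m)\le1/2\}$, possibly infinite. We claim that, for large enough $C$,
$$\sum_k\frac{(1-r_i(k))^2}k\big(\log\tfrac32-r_i(Ck)\log3\big)\ge\frac1{20m_i}.\tag{20}$$
Drop the index $i$. If $m=\infty$, then (18) forces $r\equiv1$, and both sides vanish.

Otherwise, the positive terms with $k\ge m$ sum to at least $\log(3/2)/(4m)\ge1/(10m)$.

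For the negative terms, put $v_k=1-r(k)$. If $k<m$, let $d=\lfloor(m-1)/k\rfloor$, so that $d\ge m/(2k)$. Then $1/2<r(dk)\le e^{-dv_k}$. It follows that $v_k\le\min\{1,2k/m\}$ for every $k$. Also, (18) gives
$$v_k^2\,r(Ck)\le v_k^2e^{-Cv_k}\le v_k^{3/2}/\sqrt C.$$
So the negative terms have total magnitude at most
$$\frac{\log3}{\sqrt C}\sum_k\frac{\min\{1,2k/m\}^{3/2}}k\lesssim\frac1{\sqrt C\,m}.$$
This proves (20) for a sufficiently large absolute $C$.

Divide (19) by $k$ and sum over $k$. By (17) and (20),
$$\sum_i\mathbb E[1/m_i]\lesssim K.\tag{21}$$

### Step 4: The strategy

Define
$$\ell_i(X,x)=\min_a\ \mathbb E_{Y^n\sim Q(\cdot\mid X)}L(x,Y_i,a,B_i(Y^n)).$$
A union bound over $a$ gives $r_i(m)\le|\mathcal A|e^{-m\ell_i(X,X'_i)}$. If $\ell_i(X,X'_i)>0$, this implies $m_i\le\lceil s/\ell_i(X,X'_i)\rceil$. In all cases, $\ell_i(X,X'_i)\le2s/m_i$.

To play $G$, the players share a uniform $i$ and a sample $X\sim Q(X^n)$. On question $x$, Alice gives an answer attaining $\ell_i(X,x)$. On question $y$, Bob samples his answer from $Q(B_i\mid X,Y_i=y)$, answering arbitrarily if this is undefined.

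Suppose first that $y$ is drawn from $Q(Y_i\mid X)$, independently of $x\sim\mu_X$. The expected loss is then $\frac1n\sum_i\mathbb E\,\ell_i(X,X'_i)$, which is $O(sK/n)$ by (21). In the actual game $y\sim\mu_Y$, and superadditivity gives
$$\frac1n\sum_i\mathbb E\,D\big(Q(Y_i\mid X)\,\|\,\mu_Y\big)\le K/n.$$
By the second inequality in (1), the actual expected loss is also $O(sK/n)$. Therefore $\varepsilon\lesssim sK/n$. ∎

## References

- **[BEHW87]** A. Blumer, A. Ehrenfeucht, D. Haussler, M. Warmuth. Occam's razor. *Information Processing Letters*, 1987.
- **[BG15]** M. Braverman, A. Garg. Small value parallel repetition for general games. STOC 2015.
- **[BRRRS09]** B. Barak, A. Rao, R. Raz, R. Rosen, R. Shaltiel. Strong parallel repetition theorem for free projection games. APPROX-RANDOM 2009.
- **[DS14]** I. Dinur, D. Steurer. Analytical approach to parallel repetition. STOC 2014; arXiv:1305.1979.
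- **[Ent26]** Parallel repetition for entangled games via conditional relative entropy. arXiv:2610.21410, 2026.
- **[FV02]** U. Feige, O. Verbitsky. Error reduction by parallel repetition: a negative result. *Combinatorica*, 2002.
- **[Hol09]** T. Holenstein. Parallel repetition: simplification and the no-signaling case. *Theory of Computing*, 2009; STOC 2007.
- **[Mos14]** D. Moshkovitz. Parallel repetition from fortification. FOCS 2014.
- **[MRY16]** D. Moshkovitz, G. Ramnarayan, H. Yuen. A no-go theorem for derandomized parallel repetition: beyond Feige–Kilian. APPROX-RANDOM 2016.
- **[MT07]** F. McSherry, K. Talwar. Mechanism design via differential privacy. FOCS 2007.
- **[Rao11]** A. Rao. Parallel repetition in projection games and a concentration bound. *SIAM J. Comput.*, 2011.
- **[Raz98]** R. Raz. A parallel repetition theorem. *SIAM J. Comput.*, 1998.
- **[Raz11]** R. Raz. A counterexample to strong parallel repetition. *SIAM J. Comput.*, 2011; FOCS 2008.
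- **[RR12]** R. Raz, R. Rosen. A strong parallel repetition theorem for projection games on expanders. CCC 2012; ECCC TR10-142.
- **[Sur26]** D. Suruga. The exact communication threshold for parallel repetition. arXiv:2611.01339, 2026.
- **[SZ20]** T. Steinke, L. Zakynthinou. Reasoning about generalization via conditional mutual information. COLT 2020.
- **[TTV09]** L. Trevisan, M. Tulsiani, S. Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. CCC 2009.
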